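\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\BB{\mathbb{B}}
\def\eps{\varepsilon}
\def\HP{\{x_d=0\}}
\def\Cyl{\mathcal{C}}
\def\Lj{\mathcal{L}_j}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Analyticity of the singular set]{Analyticity of the singular set in the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the thin obstacle problem in $\R^d$, we prove that the singular set is a real analytic manifold of dimension $d-2$ away from a set of dimension at most $d-3$, and that the solution is harmonic across this manifold. The bound $d-3$ is optimal. The main step is a strong unique continuation theorem at singular points, whose proof uses the sign of the contact pressure.
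\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In the \emph{thin obstacle problem}, one looks for a function $u$, even with respect to $x_d$, that satisfies
\begin{equation}\label{TOP}
\begin{cases}
\Delta u\le 0 &\text{in }B_1\subset\R^d,\\
u\ge 0 &\text{on }B_1\cap\HP,\\
\Delta u=0 &\text{in }B_1\setminus\Lambda(u).
\end{cases}
\end{equation}
Here $\Lambda(u)=\{u=0\}\cap\HP$ is the \emph{contact set}. Its boundary within $\HP$ is the \emph{free boundary} $\Gamma(u)$. The nonnegative measure
$$\mu=-\Delta u$$
is the force exerted by the obstacle, and we call it the \emph{pressure}. Throughout, $d\ge3$ and $u\not\equiv0$.

Solutions are $C^{1,1/2}$ up to the hyperplane from either side \cite{AC}. Almgren's monotonicity formula assigns a \emph{frequency} to each contact point \cite{ACS}, and we write $\Lambda_\lambda(u)$ for the set of points with frequency $\lambda$. The set $\Lambda_{3/2}(u)$ is open in $\Gamma(u)$ and is a real analytic manifold of dimension $d-2$, see \cite{ACS,DS,KPS}. The whole free boundary is $(d-2)$-rectifiable by Focardi--Spadaro \cite{FoS}. For points with odd frequency we refer to \cite{FRS,SY,CV,Fe}.

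This paper is about the \emph{singular set}
$$\Sigma(u)=\bigcup_{m=2,4,6,\dots}\Lambda_m(u).$$
Garofalo--Petrosyan \cite{GP} identified it as the set of free boundary points where $\Lambda(u)$ has density zero. They proved that for $m$ even and $x_0\in\Lambda_m(u)$, the rescalings
$$u_{x_0,r}(x)=r^{-m}u(x_0+rx)$$
converge as $r\to0$ to a nonzero element $p_{x_0}$ of $\mathcal P_m^+$. This is the set of $m$-homogeneous harmonic polynomials that are even in $x_d$ and nonnegative on $\HP$. The \emph{spine} of $p_{x_0}$ is the space of vectors $e\in\HP$ with $\partial_ep_{x_0}\equiv0$. The stratum $\Lambda_m^n(u)$, $0\le n\le d-2$, consists of the points whose spine has dimension $n$.

In \cite{GP} each stratum is covered by $C^1$ manifolds. Colombo--Spolaor--Velichkov \cite{CSV} obtained a logarithmic modulus for these manifolds, and Savin--Yu \cite{SY} improved its exponent. After discarding a set of dimension $d-3$, one has a covering of class $C^{1,1}$, by Fern\'andez-Real--Jhaveri \cite{FJ} and Franceschini--Serra \cite{FrS}. The latter authors ask whether the free boundary is smooth once a lower dimensional set is removed. They also expect that, outside a set of dimension $d-3$, the solution touches the obstacle to infinite order at singular points.

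A covering theorem does not describe the free boundary near a singular point. It allows $\Sigma(u)$ to be a Cantor subset of a manifold, with small components of the contact set accumulating at each of its points. For $C^\infty$ obstacles the contact set can indeed be an arbitrary closed set \cite{FR}. In the classical obstacle problem with analytic data, such behavior is excluded in the plane by Sakai \cite{Sa}; in higher dimensions, $C^2$ and $C^\infty$ coverings were found by Figalli--Serra \cite{FiS} and Franceschini--Zato\'n \cite{FZ}.

Our main result excludes it for \eqref{TOP}, in every dimension and at every even frequency, outside a set of the optimal size.

\begin{thm}\label{Main}
Suppose that $u$ solves \eqref{TOP}. There is a set $\Sigma_a(u)\subset\Sigma(u)$ such that
\begin{enumerate}
\item $\Sigma_a(u)$ is relatively open in $\Lambda(u)$, and is a real analytic manifold of dimension $d-2$;
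\item $u$ is harmonic in a neighborhood of $\Sigma_a(u)$;
\item $\Sigma(u)\setminus\Sigma_a(u)$ has Hausdorff dimension at most $d-3$.
\end{enumerate}
\end{thm}

\begin{rem}
In particular, the singular points in the support of the pressure form a set of dimension at most $d-3$. This confirms the expectation from \cite{FrS} in a stronger form: the pressure vanishes identically, and not only to infinite order. The bound in (3) is attained by the even harmonic polynomial with trace $x_1^2x_2^2$ on $\HP$. The theorem applies to any analytic obstacle, since one can subtract its even harmonic extension locally.
\end{rem}

Theorem \ref{Main} comes from an alternative that holds at individual points. Call $x_0\in\Sigma(u)$ \emph{nondegenerate} if the zero set of $p_{x_0}$ in $\HP$ equals its spine. All points of $\Lambda_m^{d-2}(u)$ and all points of $\Lambda_2(u)$ are nondegenerate.

\begin{thm}\label{Dichotomy}
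Suppose that $u$ solves \eqref{TOP}, and that $x_0\in\Lambda_m^n(u)$ is a nondegenerate singular point with $n\ge1$. Then one of the following holds.

a) In a neighborhood of $x_0$, the function $u$ is harmonic, and $\Lambda(u)=\Lambda_m(u)$ is a real analytic manifold of dimension $n$.

b) Every sequence $r_i\to0$ has a subsequence along which all limit points of the sets $(\Lambda_m(u)-x_0)/r_i$ lie in the spine of $p_{x_0}$, and in the zero set of a nontrivial homogeneous polynomial on this spine.

The nondegenerate points of $\Lambda_m^n(u)$ where a) fails form a set of Hausdorff dimension at most $n-1$. If $n=1$, each of them is isolated in $\Lambda_m(u)$.
\end{thm}

Thus every stratum of $\Lambda_2(u)$ is analytic outside a set of lower dimension. Under the hypotheses of Barrios--Figalli--Ros-Oton \cite{BFR}, we obtain an optimal partial regularity theorem for the entire free boundary.

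\begin{cor}\label{Punch}
Let $\varphi\in C^4(\R^{d-1})$. Suppose that $\{\varphi>0\}$ is nonempty and bounded, and that $\varphi$ is analytic and superharmonic in this set. Let $U$ be the solution to
$$\min\{(-\Delta)^{1/2}U,\,U-\varphi\}=0\ \text{ in }\R^{d-1},\qquad U\to0\text{ at infinity}.$$
Then $\partial\{U>\varphi\}$ is a real analytic hypersurface of $\R^{d-1}$ outside a closed set of Hausdorff dimension at most $d-3$.
\end{cor}

\begin{rem}
Our results concern even frequencies only. We do not address the other frequencies above $2$, nor the fine structure of degenerate points in the lower strata.
\end{rem}

We now describe the proof. In a ball $B_r$, we subtract from $u$ the Newtonian potential of the pressure. The result is a harmonic function, which may violate the constraint on $\HP$. It has an analytic $n$-dimensional \emph{valley}, and its jet of order $m-1$ along the valley is its \emph{defect}. Let $E(r)$ be the sum of the sizes of the defect and of the pressure at scale $r$, see \eqref{DefE}. Approximating by functions that need not respect the constraint, while keeping track of their failure to do so, is in the spirit of \cite{SY}.

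A three-annulus argument, of the type introduced by Simon \cite{Si}, gives alternative b) unless $E$ vanishes to infinite order. The main lemma deals with that case.

\begin{lem}\label{UCP}
Suppose that $0$ is a nondegenerate singular point whose spine has positive dimension. If $E(r)=O(r^N)$ for every $N$, then $E(r)=0$ for all small $r$.
\end{lem}

The difficulty is that the Taylor series of $u$ is not known to converge, so there is no fixed solution to compare $u$ with. We use instead an iteration of Newton type in complex domains. Each step multiplies the order of decay of the pressure by a fixed factor, and loses a small fraction of the radius. If $n\le d-3$, the gain comes from the small capacity of a tube around the valley. In the main case $n=d-2$ this capacity is only logarithmically small, which is not enough. There the gain comes from the sign of $\mu$. We show that the Taylor coefficients of a positive potential, restricted to a curved analytic manifold, cannot cancel (Lemma \ref{Pringsheim}). This is a quantitative relative of Pringsheim's theorem on power series with positive coefficients. It uses the fact that the Newtonian kernel of $\R^{n+2}$, restricted to $\R^n$, is Hua's Cauchy kernel for the Lie ball \cite{Hua}.

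Section 2 contains preliminaries. In Section 3 we study points where the defect has finite order. In Section 4 we prove the positivity lemma and run the iteration. In Section 5 we deduce Lemma \ref{UCP} and the main results.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Singular points}
Since $u$ is locally Lipschitz, $\mu$ has a locally bounded density with respect to $\mathcal H^{d-1}$ on $\HP$. Hence the potentials of its restrictions are continuous. We set
$$q=d-2,\qquad\Phi(x)=c_d|x|^{-q},\qquad-\Delta\Phi=\delta_{\{0\}}.$$

Besides the convergence of $u_{x_0,r}$, we use two results from \cite{GP}. First, $\Lambda_m^n(u)$ lies in a countable union of $C^1$ manifolds of dimension $n$. Second, for $x_0\in\Lambda_m(u)$ and any $p\in\mathcal P_m^+$, the Monneau quantity $\|u_{x_0,r}-p\|_{L^2(\partial B_1)}$ is nondecreasing in $r$.

Suppose that $0\in\Lambda_m(u)$, with blow-up $p$. The absolute value of the difference of two solutions is subharmonic. So Monneau's formula gives, for each $\delta>0$, a radius $r_0>0$ with
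\begin{equation}\label{Monneau}
\|u_{x,r}-p\|_{L^\infty(B_2)}\le\delta\qquad\text{for }x\in\Lambda_m(u)\cap B_{r_0},\ 0<r\le r_0.
\end{equation}

From now on $p$ is a fixed nondegenerate blow-up, whose spine has dimension $n\ge1$. We choose coordinates
$$x=(z,t,x_d)\in\R^n\times\R^l\times\R,\qquad l=d-1-n\ge1,$$
such that $p=p(t,x_d)$ and $p(t,0)\ge c|t|^m$. The $z$-component of a point $y$ is denoted by $\bar y$. Constants $c,C$ depend only on $d$ and $p$, unless indicated otherwise.

\subsection{Holomorphic extensions}
For $w\in\C^N$, put $w^2=\sum w_i^2$. One can write $w=e^{i\theta}(a+ib)$ with $a,b$ real and orthogonal, and $\|w\|=|a|+|b|$ defines a norm, the \emph{Lie norm} (see \cite{Mo}). It satisfies $|w|\le\|w\|\le\sqrt2|w|$, and agrees with $|w|$ on complex multiples of real vectors. Its open balls centered at $0$, in $\C^n$ or $\C^d$, are denoted by $\BB_r$.

For real $y\neq0$ we have $(x-y)^2=|y|^2(1-\xi_1)(1-\xi_2)$ with $|\xi_1|,|\xi_2|\le\|x\|/|y|$. Indeed, if $x=a+ib$ with $a\perp b$ and $|y|=1$, then $x\cdot y$ lies in the solid ellipse with semi-axes $|a|,|b|$, and $\xi\mapsto(\xi+x^2/\xi)/2$ maps $\{|\xi|>\|x\|\}$ to its exterior. Therefore $\Phi(\cdot-y)$ extends holomorphically to $\BB_{|y|}$, and its homogeneous Taylor components satisfy
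\begin{equation}\label{Kernel}
\Phi(x-y)=\sum_{i\ge0}\Phi_i(x,y),\qquad|\Phi_i(x,y)|\le C(1+i)^q\,\|x\|^i\,|y|^{-q-i}.
\end{equation}
In the same way, Poisson's formula extends a harmonic function $h$ from $B_r$ to $\BB_r$, with $\sup_{\BB_{(1-\eps)r}}|h|\le C_\eps\sup_{B_r}|h|$.

Let $F$ be holomorphic in $\BB_r$, with $|F|\le1$. Restricting to complex lines, we see that its component of degree $i$ is bounded by $(\|w\|/r)^i$. If $F$ vanishes to order $i$ at the origin, then $F$ itself obeys this bound (Schwarz's lemma).

\subsection{The valley and the defect}
The linear map $t\mapsto D_t^{m-1}p(t,0)$ is injective, because $p(t,0)>0$ for $t\ne0$. Composing with a left inverse, we find a vector $T$ of $l$ real constant coefficient operators in $t$, homogeneous of order $m-1$, such that
$$Tp(t,0)=t.$$

\begin{lem}\label{Valley}
Given $\eps\in(0,1)$, the following holds for small $\delta$. Let $x_0=(z_0,t_0,0)$ be real, with $|t_0|\le1$, and let $0<r\le1$. Suppose that $h$ is holomorphic in $x_0+\BB_r$ and real at real points, that
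\begin{equation}\label{Close}
|D^i(h-p)|\le\delta\qquad\text{for }0\le i\le m
\end{equation}
in this ball, and that $|Th(x_0)|\le\delta r$. Then for each $z\in z_0+\BB_{(1-\eps)r}$, the equation $Th(z,t,0)=0$ has a unique solution $t=g(z)$ with $|t-t_0|<\eps r/2$. The function $g$ is holomorphic and real at real points, and
$$|g-t_0|\le C\delta r,\qquad|\nabla g|\le C\delta.$$
\end{lem}

\begin{proof}
We have $Th(z,t,0)=t-t_0+f(z,t)$, with $|\nabla f|\le C\delta$ and $|f|\le C\delta r$. The conclusion follows from the contraction principle and the implicit function theorem.
\end{proof}

We call the graph of $g=g_h$ the \emph{valley} of $h$. The \emph{defect} of $h$ is the holomorphic vector
$$a_h=(a_\alpha)_{|\alpha|<m},\qquad a_\alpha(z)=\partial_t^\alpha h(z,g(z),0),$$
and $|a|=\max_\alpha|a_\alpha|$. The defect of $r^{-m}h(x_0+r\,\cdot)$ is $S_r(a_h(z_0+\cdot))$, where
$$(S_ra)_\alpha(z)=r^{|\alpha|-m}a_\alpha(rz).$$
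Taylor's formula in $t$ gives
\begin{equation}\label{Taylor}
h(z,t,0)=\sum_{|\alpha|<m}\frac{a_\alpha(z)}{\alpha!}(t-g(z))^\alpha+p(t-g(z),0)+O(\delta|t-g(z)|^m).
\end{equation}
In particular, at real points of the ball,
\begin{equation}\label{Lower}
h(z,t,0)\ge c|t-g(z)|^m-C|a(z)|.
\end{equation}

\begin{lem}
i) Let $h,\tilde h$ have valleys $g,\tilde g$ and defects $a,\tilde a$. If both functions satisfy \eqref{Close} on the segment from $(z,g(z),0)$ to $(z,\tilde g(z),0)$, then
\begin{equation}\label{Lip}
|g-\tilde g|(z)+|a-\tilde a|(z)\le C\max_{i<m}|D^i(h-\tilde h)(z,\tilde g(z),0)|.
\end{equation}

ii) In Lemma \ref{Valley}, let $h$ be harmonic and even in $x_d$, and let $g(z_0)=t_0$. Then for $\rho\le(1-\eps)r$,
\begin{equation}\label{Jet}
|D^ih(x_0)|\le C\rho^{-i}\sup_{z_0+\BB_\rho}|a|\qquad\text{for }i<m.
\end{equation}
\end{lem}

\begin{proof}
On the segment, $D_tTh=I+O(\delta)$. Hence $|g-\tilde g|\le2|Th(z,\tilde g,0)|=2|T(h-\tilde h)(z,\tilde g,0)|$. The bound on $a-\tilde a$ follows, since $D^ih$ is bounded on the segment for $i\le m$.

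The sum in \eqref{Taylor} has the same jet of order $m-1$ at $x_0$ as $h(z,t,0)$. Cauchy's estimates for this sum give \eqref{Jet} for derivatives in $(z,t)$. Derivatives in $x_d$ are then controlled by evenness and by $\Delta h=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The order of the defect}

We say that a solution $u$ in $B_2$ is \emph{$\delta$-flat} if $\|u-p\|_{L^\infty(B_2)}\le\delta$. Its contact set then lies in $\{|t|\le C\delta^{1/m}\}$. Testing $\mu=-\Delta(u-p)$ against a cutoff function gives $\mu(B_{3/2})\le C\delta$. The function $u-p-\Phi*(\mu|_{B_{3/2}})$ is harmonic in $B_{3/2}$, with $L^1$ norm at most $C\delta$. It follows that $\Phi*(\mu|_{B_{3/2}})\le C\delta$ in $B_1$. As $\mu\ge0$, the harmonic function
$$h=u-\Phi*(\mu|_{B_1})$$
satisfies $|h-p|\le C\delta$ in $B_1$. Lemma \ref{Valley}, with $r=3/4$, defines its defect $a[u]$ in $\BB_{1/2}$. We write $\|a\|_*=\sup_{\BB_{1/2}}|a|$, and set
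\begin{equation}\label{DefE}
E[u]=\mu(B_1)+\|a[u]\|_*,\qquad E(x,r)=E[u_{x,r}],\qquad E(r)=E(0,r).
\end{equation}
Note that $E[u]\le C\delta$. Changing the ball changes $h$ by the potential of a part of $\mu$. So by \eqref{Kernel} and \eqref{Lip}, if $\delta$ is small depending on $\lambda\in(0,1)$, then
\begin{equation}\label{Comparable}
E(r)\le C_\lambda E(1)\qquad\text{for }\lambda\le r\le1.
\end{equation}

\begin{lem}\label{Compactness}
Suppose that the solutions $u_i$ converge to $p$ uniformly in $B_2$, and that $E[u_i]\le\eps_i$ with $\eps_i>0$. Along a subsequence, there is a holomorphic vector $A$ in $\BB_{1/4}$, with $|A|\le C$, that has the following property. If $x_i\in\HP$ converge to $(z_0,0,0)$, and $|z_0|+r<1/4$, then
$$\frac{a[(u_i)_{x_i,r}]}{\eps_i}\to S_r(A(z_0+\cdot))\text{ in }\|\cdot\|_*,\qquad\frac{E[(u_i)_{x_i,r}]}{\eps_i}\to\|S_r(A(z_0+\cdot))\|_*.$$
\end{lem}

\begin{proof}
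Let $\nu_i=\mu_i|_{B_{1/2}}$. On its support $u_i=0$, so \eqref{Lower} gives $\Phi*\nu_i\le-h_i\le C\eps_i$ there. By the energy characterization of Newtonian capacity,
\begin{equation}\label{Capacity}
\nu_i(\R^d)\le C\,\mathrm{cap}(\supp\nu_i)\sup_{\supp\nu_i}\Phi*\nu_i.
\end{equation}
The supports shrink to a compact subset of the spine, which has codimension at least two and hence zero capacity. Therefore $\mu_i(B_{1/2})=o(\eps_i)$.

Let $h_i'=u_i-\Phi*\nu_i$. By \eqref{Lip}, its defect $a_i'$ is bounded by $C\eps_i$ in $\BB_{1/4}$. Along a subsequence, $a_i'/\eps_i\to A$ locally uniformly. The function $u_i-\Phi*(\mu_i|_{B_r(x_i)})$ differs from $h_i'$ by the potential of a measure of mass $o(\eps_i)$ that vanishes in $B_r(x_i)$. One more application of \eqref{Lip} concludes the proof.
\end{proof}

\begin{lem}\label{ThreeAnnuli}
For each $\kappa\in\R\setminus\mathbb Z$ there are $\lambda\in(0,1/8)$ and $\delta>0$ such that, for $\delta$-flat solutions,
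$$E(\lambda)\ge\lambda^\kappa E(1)\quad\Longrightarrow\quad E(\lambda^2)\ge\lambda^\kappa E(\lambda).$$
\end{lem}

\begin{proof}
Fix $\lambda$, and suppose that the implication fails along a sequence $u_i\to p$. Lemma \ref{Compactness}, with $\eps_i=\lambda^{-\kappa}E_i(\lambda)$, gives a vector $A$ with
$$|A|\le C\text{ in }\BB_{1/4},\qquad\|S_\lambda A\|_*=\lambda^\kappa,\qquad\|S_{\lambda^2}A\|_*\le\lambda^{2\kappa}.$$
Group the Taylor series as $A=\sum_{N\ge-m}A_N$, where $S_rA_N=r^NA_N$. Cauchy's estimates give $\|A_N\|_*\le C2^N$ and $\|A_N\|_*\le\lambda^{2(\kappa-N)}$. Hence
$$1\le\sum_{N<\kappa}\lambda^{\kappa-N}+C\sum_{N>\kappa}2^N\lambda^{N-\kappa},$$
which is false when $\lambda$ is small depending on $\kappa$.
\end{proof}

\begin{prop}\label{FiniteOrder}
Suppose that $0\in\Lambda_m(u)$ has blow-up $p$. Then either $E(r)=O(r^N)$ for every $N$, or alternative b) of Theorem \ref{Dichotomy} holds at $0$.
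\end{prop}

\begin{proof}
Assume that the first possibility fails. Then $E(r)>0$ for small $r$, by \eqref{Comparable}, and
$$N=\liminf_{r\to0}\frac{\log E(r)}{\log r}\in[0,\infty).$$
Let $\kappa\notin\mathbb Z$, and take $\lambda$ from Lemma \ref{ThreeAnnuli}. If the inequality $E(\lambda r)\ge\lambda^\kappa E(r)$ holds at one small radius $r$, then it holds at all the radii $\lambda^ir$, and so $N\le\kappa$. If it fails at all small radii, then $N\ge\kappa$. Using \eqref{Comparable}, we get for $s\le r\le r_\kappa$,
\begin{align*}
E(s)&\ge c_\kappa(s/r)^\kappa E(r)\qquad\text{if }\kappa>N,\\
E(s)&\le C_\kappa(s/r)^\kappa E(r)\qquad\text{if }\kappa<N.
\end{align*}

Let $r_i\to0$. We can apply Lemma \ref{Compactness} to $u_{0,Rr_i}$ for each $R\ge1$, and take a diagonal subsequence. This gives an entire vector $A$ for which the conclusion of that lemma holds with $u_i=u_{0,r_i}$ and $\eps_i=E(r_i)$, for all real $z_0$ and all $r>0$. We have $\|A\|_*=1$. Moreover, $\|S_RA\|_*\le C_\kappa R^\kappa$ when $R\ge1$ and $\kappa>N$, and also when $R\le1$ and $\kappa<N$. Hence $N$ is an integer and $A=A_N$. Each component of $A$ is thus a homogeneous polynomial.

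Now let $x_i\in\Lambda_m(u)$, with $x_i/r_i\to x_\infty$. The point $x_\infty$ is a zero of $p$ in $\HP$, so $x_\infty=(z_0,0,0)$. Take $\lambda$ corresponding to $\kappa=-1/2$. By \eqref{Monneau}, Lemma \ref{ThreeAnnuli} applies with center $x_i$ at all small scales, uniformly in $i$. Since $E(x_i,r)$ stays bounded as $r\to0$, we must have $E(x_i,\lambda r)\le\lambda^{-1/2}E(x_i,r)$ at all these scales. Passing to the limit,
$$\|S_{\lambda^k}(A(z_0+\cdot))\|_*\le\lambda^{-k/2}\|A(z_0+\cdot)\|_*\qquad\text{for all }k\ge0.$$
The left-hand side is at least $\lambda^{-k}|A(z_0)|$, so $A(z_0)=0$. Any nonzero component of $A$ serves as the polynomial in b).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Improving the decay of the pressure}

\subsection{A positivity lemma}
In this subsection $l=1$, so that $q=n$. Let $d\theta$ be the normalized measure on $\mathbb S^{n-1}$. For $F$ holomorphic near $0\in\C^n$, the spherical mean of its component of degree $j$ is
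\begin{equation}\label{DefL}
\Lj[F]=\frac1{2\pi i}\oint_{|\zeta|=s}\int_{\mathbb S^{n-1}}F(\zeta\theta)\,\zeta^{-j-1}\,d\theta\,d\zeta,\qquad s\text{ small}.
\end{equation}
If $F$ is holomorphic in $\BB_\rho$, then $|\Lj[F]|\le\rho^{-j}\sup_{\BB_\rho}|F|$.

\begin{lem}\label{Pringsheim}
Given $\eps\in(0,1)$, there are $\delta>0$ and $j_0$ with the following property. Let $\eta\in\R^n\setminus\{0\}$. Let $g$ be holomorphic in $\BB_{(1+\eps)|\eta|}$ and real at real points, with $g(0)=0$ and $|\nabla g|\le\delta$. Put $\gamma(z)=(z,g(z),0)$. If $j\ge j_0$ is even, and $y=(\eta,t,0)$ is real with $|t-g(\eta)|\le e^{-\eps j}|\eta|$, then
$$\Lj[\Phi(\gamma(\cdot)-y)]\ge\frac{c_d}2\,|\eta|^{-n-j}.$$
\end{lem}

\begin{proof}
By scaling, $|\eta|=1$. Constants in this proof depend on $\eps$. On $\BB_{1-\eps/2}$ we have $\|\gamma\|\le1-\eps/4$. So replacing $y$ by $\gamma(\eta)$ changes the left-hand side by at most $C(1-\eps/2)^{-j}e^{-\eps j}$, which tends to $0$. It therefore suffices to show that $F=((\gamma(\cdot)-\gamma(\eta))^2)^{-n/2}$ satisfies $\Lj[F]\ge3/4$.

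\emph{Step 1: Flattening the kernel.} Write $g(z)-g(\eta)=b(z)\cdot(z-\eta)$, where $b(z)=\int_0^1\nabla g(\eta+s(z-\eta))\,ds$. Define
$$W(z)=(z-\eta)+\frac{b\cdot(z-\eta)}{1+\sqrt{1+b^2}}\,b.$$
A direct computation gives $W^2=(\gamma(z)-\gamma(\eta))^2$. The vector $W(0)$ is real and equals $-\eta+O(\delta)$. Choose $\lambda=1+O(\delta)$ and a real rotation $\mathcal O=I+O(\delta)$ with $\lambda\mathcal OW(0)=-\eta$. The map $Z=\eta+\lambda\mathcal OW$ fixes $0$ and $\eta$, and is $C\delta$-close to the identity in $\BB_{1+\eps}$. It has a holomorphic inverse $\psi$ on $\BB_{1+\eps/2}$, and
$$\psi(0)=0,\quad\psi(\eta)=\eta,\quad|D\psi-I|\le C\delta,\quad F(\psi(Z))=\lambda^n((Z-\eta)^2)^{-n/2}.$$

\emph{Step 2: Moving the cycle.} Up to a constant factor, \eqref{DefL} is the integral of the closed form
$$F(z)\,(z^2)^{-(j+n)/2}\,dz_1\wedge\dots\wedge dz_n$$
over the cycle $(\zeta,\theta)\mapsto\zeta\theta$, with the branch $\sqrt{z^2}=\zeta$. Deform this cycle linearly to $(\zeta,\theta)\mapsto\psi(\zeta\theta)$. During the deformation $z^2=\zeta^2(1+O(\delta))$, so the branch continues. By Stokes' theorem,
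\begin{equation}\label{Moved}
\Lj[F]=\frac{\lambda^n}{2\pi i}\oint\int_{\mathbb S^{n-1}}\frac{G(\zeta,\theta)}{((\zeta\theta-\eta)^2)^{n/2}}\,\zeta^{-j-1}\,d\theta\,d\zeta,
\end{equation}
where
$$G(\zeta,\theta)=\Big(\frac{\psi(\zeta\theta)^2}{\zeta^2}\Big)^{-(j+n)/2}\det D\psi(\zeta\theta).$$

\emph{Step 3: Evaluation.} The function $G$ is holomorphic, and bounded by $Ce^{C\delta j}$, in the set where $|\zeta|<1+\eps/8$, $\theta^2=1$ and $\|\theta\|<1+\eps/8$. Expand
$$G=\sum_{i,k\ge0}\zeta^iG_{i,k}(\theta),$$
where $G_{i,k}$ is a spherical harmonic of degree $k$. Since $G(-\zeta,-\theta)=G(\zeta,\theta)$, only terms with $i+k$ even occur. We claim that
\begin{equation}\label{Coefficients}
|G_{i,k}|\le Ce^{C\delta j}e^{-c(i+k)}\qquad\text{on }\mathbb S^{n-1}.
\end{equation}
The decay in $i$ is Cauchy's estimate. For the decay in $k$ (when $n\ge2$), recall that the spherical Laplacian is the sum of the squares of the rotation fields, whose flows extend to complex times. By Cauchy's estimate along these flows, applying its $N$-th power costs at most a factor $(CN)^{2N}$. We compare this with the eigenvalue $k(k+n-2)$, and take $N$ to be a small multiple of $k$. This proves \eqref{Coefficients}.

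For a spherical harmonic $Y$ of degree $k$, Poisson's formula in $\R^n$ reads
$$\int_{\mathbb S^{n-1}}\frac{Y(\theta)}{((\zeta\theta-\eta)^2)^{n/2}}\,d\theta=\frac{\zeta^k\,Y(\eta)}{1-\zeta^2},\qquad|\zeta|<1.$$
This holds for $n=1$ as well, with $k\in\{0,1\}$. As $j$ is even, \eqref{Moved} becomes
$$\lambda^{-n}\Lj[F]=\sum_{i+k\le j}G_{i,k}(\eta)=G(1,\eta)+O(je^{C\delta j-cj}).$$
Finally, $\psi(\eta)=\eta$ gives $G(1,\eta)=\det D\psi(\eta)=1+O(\delta)$. The lemma follows for $\delta$ small and $j$ large.
\end{proof}

\subsection{The defect in cylinders}\label{Cylinders}
We return to general $l\ge1$. For the rest of this section, $u$ is a solution in $B_4$ with $\|u-p\|_{L^\infty(B_4)}\le\delta_0$, and $\mu$ denotes its pressure \emph{restricted to $B_2$}. As in Section 3, the harmonic function $u-\Phi*\mu$ is $C\delta_0$-close to $p$ in $B_2$. Also, $\supp\mu\subset\{|t|\le1/4\}$.

For real $z_0$ with $|z_0|\le1/2$, and $0<s\le1/2$, define
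$$\Cyl_s(z_0)=\{y:|\bar y-z_0|<s\},\qquad h_{z_0,s}=u-\Phi*(\mu|_{\Cyl_s(z_0)}).$$
We call the pair $(z_0,s)$ \emph{admissible} if
$$\int(s+|\bar y-z_0|)^{-q-m}\,d\mu(y)\le\delta_0.$$
This property persists when $s$ increases. For an admissible pair, \eqref{Kernel} gives
\begin{equation}\label{CylClose}
|D^i(h_{z_0,s}-p)|\le C\delta_0\quad\text{in }(z_0,t,0)+\BB_{3s/4},
\end{equation}
for all $i\le m$ and all real $t$ with $|t|\le1/2$. Hence $Th_{z_0,s}(z_0,\cdot,0)$ has a unique zero $t_0$ in this range, and $|t_0|\le C\delta_0$. Lemma \ref{Valley}, centered at $(z_0,t_0,0)$, defines the valley and the defect $a_{z_0,s}$ over $z_0+\BB_{s/2}$. We measure the pressure and the defect, without rescaling, by
$$e(z_0,s)=\mu(\Cyl_s(z_0))+\sup_{z_0+\BB_{s/2}}|a_{z_0,s}|.$$

For two admissible pairs with $|z_1-z_0|+s_1\le s/2$, we have
\begin{equation}\label{Restrict}
e(z_1,s_1)\le Cs_1^{-q-m}\,e(z_0,s).
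\end{equation}
Indeed, over $z_1+\BB_{s_1/2}$ both valleys have imaginary part $O(\delta_0s_1)$. So \eqref{CylClose} holds for both functions on the segments between the valleys, and \eqref{Lip} applies. The difference of the functions is the potential of $\mu$ restricted to $\Cyl_s(z_0)\setminus\Cyl_{s_1}(z_1)$.

\subsection{The iteration}
The next proposition says that, when the defect is negligible at the center, the order of decay of the pressure improves by any prescribed factor $K$. It is essential that the constants $2$, $3$ and $16$ in its statement do not depend on $K$.

\begin{prop}\label{Newton}
Given an integer $K\ge2$, there are $\delta_0$ small and $\tau_0$ large such that the following holds. Let $\tau\ge\tau_0$ be an integer, and $J=K\tau$. Let $(z_0,s)$ be admissible, let $16s\le r\le1/4$, and set
$$M_i=r^{i-m}\int_{\Cyl_{2r}(z_0)\setminus\Cyl_s(z_0)}|\bar y-z_0|^{-q-i}\,d\mu(y).$$
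If $M_\tau\le\delta_0$ and $e(z_0,s)\le r^{q+m}(s/r)^{3J}$, then
$$M_J\le2^J\qquad\text{and}\qquad e(z_0,r/16)\le2^{-J}.$$
\end{prop}

\begin{proof}
Choose an integer $L$ with $(1+\frac1{4m})^L\ge K$, and then $\eps\in(0,1/100)$ with $(1-6\eps)^L\ge3/4$. We take $\delta_0$ small depending on $\eps$, and finally $\tau_0$ large.

\emph{Step 1: Normalization.} Let $x_0$ be the point over $z_0$ on the valley of $h_{z_0,s}$. We replace each function $f$ by $r^{-m}f(x_0+r\,\cdot)$, and write $s$ for $s/r\le1/16$. Let $v$ and $H$ be the rescalings of $h_{z_0,s}$ and $h_{z_0,2r}$. Let $\nu$ be the rescaled pressure restricted to $\{s\le|\bar y|<2\}$. Then
$$v=H+\Phi*\nu,\qquad H\le v\le u,\qquad M_i=\int|\bar y|^{-q-i}\,d\nu,$$
and
\begin{equation}\label{Center}
g_v(0)=0,\qquad|a_v|\le s^{3J}\ \text{ in }\BB_{s/2}.
\end{equation}
Admissibility gives $M_i\le C\delta_0$ for $i\le m$. Together with \eqref{Jet} and \eqref{Center}, this gives $|D^iH(0)|\le C\delta_0$ for $i<m$. The case $i=m$ of \eqref{CylClose} is invariant under the rescaling. Hence, with $\delta=C\delta_0$,
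$$|H-p|\le\delta\ \text{ in }\BB_{3/2},\qquad M_0\le\delta,\qquad M_\tau\le\delta,\qquad\nu(\R^d)\le1.$$

Suppose that $y=(\eta,t,0)\in\supp\nu$, with $|\eta|\le1$. Then $H(y)\le u(y)=0$. By \eqref{CylClose}, the bound on $D^m(H-p)$ holds on the whole segment from $(\eta,0,0)$ to $y$. Taylor's formula gives $0\ge c|t|^m-C\delta(1+|t|^{m-1})$, and so
\begin{equation}\label{Rough}
|t|\le C\delta^{1/m}\le\eps/2.
\end{equation}

Steps 2--5 prove the following claim.

\smallskip\noindent
\textbf{Claim.} \emph{Suppose that $\tau\le k\le J$, $3/4\le\rho\le1$ and $M_k\le\delta\rho^{-k}$. Let $j$ be the largest even integer not exceeding $(1+\frac1{2m})k$. Then $M_j\le\delta((1-6\eps)\rho)^{-j}$.}
\smallskip

We use the radii $\rho_1=(1-\eps)\rho$, $\rho_2=(1-4\eps)\rho$ and $\rho_3=(1-5\eps)\rho$. Since $\tau_0$ is chosen last, it is enough to show that
\begin{equation}\label{Goal}
\int_{|\bar y|\le\rho_2}|\bar y|^{-q-j}\,d\nu\le C_\eps k^C\rho_3^{-j}.
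\end{equation}

\emph{Step 2: The Taylor polynomial.} Let $P$ be the Taylor polynomial of $v$ at $0$ of degree $k-1$. By H\"older's inequality, $M_i\le\delta\rho^{-i}$ for all $i\le k$. So \eqref{Kernel} gives $|P-p|\le C_\eps\delta$ in $\BB_{(1-\eps/3)\rho}$. Also $TP(0)=0$. By Cauchy's estimates and Lemma \ref{Valley}, $g_P$ and $a_P$ are defined in $\BB_{\rho_1}$, with
$$g_P(0)=0,\qquad|\nabla g_P|+|a_P|\le C_\eps\delta.$$
Since $v-P=O(|x|^k)$, estimate \eqref{Lip} shows that
\begin{equation}\label{Agree}
|g_P-g_v|+|a_P-a_v|=O(|z|^{k-m+1})\qquad\text{as }z\to0.
\end{equation}
Thus $a_P$ and $a_v$ have the same Taylor polynomial of degree $k-m$. By \eqref{Center}, this polynomial is bounded in $\BB_1$ by $2s^{3J}(2/s)^J\le s^J$. Schwarz's lemma gives
\begin{equation}\label{DefectP}
|a_P(z)|\le s^J+(\|z\|/\rho_1)^{k-m+1}\qquad\text{in }\BB_{\rho_1}.
\end{equation}

\emph{Step 3: Localization of the pressure.} Let $s\le\varrho\le(1-3\eps)\rho$. For real $x$ with $|x|\le\varrho$, we claim that
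\begin{equation}\label{OneSided}
v(x)-P(x)\ge\Phi*(\nu|_{\overline B_\varrho})(x)-C_\eps k^{q+1}(\varrho/\rho_1)^k.
\end{equation}
The Taylor remainder of $H$ is $O(\varrho^k)$. For $|y|\ge(1+\eps)\varrho$, we use
$$\sum_{i\ge k}|\Phi_i(x,y)|\le C_\eps k^q\varrho^k|y|^{-q-k}.$$
For $|y|<(1+\eps)\varrho$, we use $\Phi\ge0$ and
$$\sum_{i<k}|\Phi_i(x,y)|\le Ck^{q+1}((1+\eps)\varrho)^k|y|^{-q-k}.$$
Integrating in $\nu$, and recalling that $|y|\ge|\bar y|$ and $M_k\le\rho^{-k}$, we get \eqref{OneSided}.

Now let $y=(\eta,t,0)\in\supp\nu\cap\overline B_\varrho$. Then $v(y)\le0$. We combine \eqref{OneSided} with \eqref{Lower} for $P$, and with \eqref{DefectP}. As $s^J\le\varrho^k$, the result is
\begin{equation}\label{Local}
|t-g_P(\eta)|^m+\Phi*(\nu|_{\overline B_\varrho})(y)\le\Theta(\varrho):=C_\eps k^{q+1}(\varrho/\rho_1)^{k-m+1}.
\end{equation}
If $y\in\supp\nu$ and $|\eta|\le\rho_2$, then \eqref{Rough} allows us to take $\varrho=|y|$. Since $\varrho/\rho_1\le1-2\eps$, we obtain $|t-g_P(\eta)|\le e^{-\eps k/m}|y|$. Consequently, at all such points,
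\begin{equation}\label{Fine}
|y|\le(1+\eps)|\eta|,\qquad|t-g_P(\eta)|\le e^{-\eps j/(2m)}|\eta|.
\end{equation}

\emph{Step 4: The case $l\ge2$.} For $w\le1$, the $w$-neighborhood of the real valley of $P$ is covered by $Cw^{-n}$ balls of radius $w$. Its capacity is therefore at most $Cw^{q-n}\le Cw$. Arguing as in \eqref{Capacity}, we deduce from \eqref{Local} that $\nu(\overline B_\varrho)\le C\Theta(\varrho)^{1+1/m}$. By \eqref{Fine}, for $s\le\varrho\le\rho_2$,
$$\nu(\{|\bar y|\le\varrho\})\le C_\eps k^C(\varrho/\rho_2)^{(1+1/m)(k-m+1)}.$$
The exponent is at least $q+j+1$. Integration in $\varrho$ gives \eqref{Goal}.

\emph{Step 5: The case $l=1$.} Let $\gamma(z)=(z,g_P(z),0)$. Near $z=0$ we have $v\circ\gamma=H\circ\gamma+\int\Phi(\gamma-y)\,d\nu(y)$. Hence
\begin{equation}\label{Identity}
\int\Lj[\Phi(\gamma-y)]\,d\nu(y)=\Lj[v\circ\gamma]-\Lj[H\circ\gamma].
\end{equation}
Apply \eqref{Taylor} to $v$, with $t=g_P(z)$. By \eqref{Center}, the sum in that formula is holomorphic and bounded by $Cs^{3J}$ in $\BB_{s/2}$. By \eqref{Agree}, the remaining terms vanish at $0$ to order $m(k-m+1)>j$. As $j\le\frac54J$, it follows that
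$$|\Lj[v\circ\gamma]|\le Cs^{3J}(2/s)^j\le1.$$
In $\BB_{\rho_3}$ we have $\|\gamma\|\le\rho_2-\eps/2$. So in this ball $H\circ\gamma$ is bounded by $C$, and $\Phi(\gamma-y)$ is bounded by $C_\eps$ whenever $|\bar y|>\rho_2$. These terms contribute at most $C_\eps\rho_3^{-j}$ to \eqref{Identity}.

For $y\in\supp\nu$ with $|\bar y|\le\rho_2$, estimate \eqref{Fine} lets us apply Lemma \ref{Pringsheim}, with $\eps/(2m)$ in place of $\eps$. It gives $\Lj[\Phi(\gamma-y)]\ge c|\bar y|^{-q-j}$. Since $\nu\ge0$, identity \eqref{Identity} yields \eqref{Goal}. The Claim is proved.

\emph{Step 6: Conclusion.} We start from $k=\tau$ and $\rho=1$. Each use of the Claim multiplies $k$ by at least $1+\frac1{4m}$. After at most $L$ uses, $k$ reaches or passes $J$, and H\"older's inequality gives
$$M_J\le\delta(4/3)^J.$$
This is the first assertion.

Let $P$ be the polynomial from Step 2 with $k=J$ and $\rho=3/4$. The rescaling of $h_{z_0,r/16}$ is $h=H+\Phi*(\nu|_{\{|\bar y|\ge1/16\}})$. Therefore $h-P$ is the sum of the Taylor remainder of $H$ and of
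$$\int_{|\bar y|\ge1/16}\sum_{i\ge J}\Phi_i(\cdot,y)\,d\nu-\int_{|\bar y|<1/16}\sum_{i<J}\Phi_i(\cdot,y)\,d\nu.$$
By \eqref{Kernel},
$$|h-P|\le CJ^{q+1}16^{-J}(1+M_J)\le CJ^{q+1}12^{-J}\qquad\text{in }\BB_{3/64}.$$
Cauchy's estimates, \eqref{Lip} and \eqref{DefectP} give the same bound for $a_h$ in $\BB_{1/32}$. The rescaled pressure of $\{|\bar y|<1/16\}$ is at most $s^{3J}+16^{-J}M_J$. The sum of these two bounds is less than $2^{-J}$, and undoing the rescaling only decreases both quantities.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Unique continuation and the structure of the singular set}

We use Proposition \ref{Newton} twice. Centered at the origin, it upgrades infinite order vanishing to exponential decay. Centered at nearby points, it lets us push a barrier outward until the pressure vanishes in a whole cylinder.

\begin{proof}[Proof of Lemma \ref{UCP}]
Fix $\beta=10^6$ and $K=4^{4\beta}$. Take $\delta_0$ and $\tau_0$ from Proposition \ref{Newton}. Enlarging $\tau_0$, we may assume that $\tau_0>m$ and $4^m2^{-\tau_0}\le\delta_0$. Constants in this proof may depend on these numbers.

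Near the origin the contact set lies in $\{|t|\le|z|\}$, and $\mu(B_r)=O(r^N)$ for every $N$. So all negative powers of $|\bar y|$ are $\mu$-integrable near $0$. After replacing $u$ by $u_{0,\rho}$ for a small $\rho$, we are in the setting of Subsection \ref{Cylinders}, with $\supp\mu\subset\{|t|\le|z|\}$ and
\begin{equation}\label{Start}
\int|\bar y|^{-q-\tau_0}\,d\mu\le\delta_0,\qquad\int|\bar y|^{-q-m}\,d\mu\le(5\beta)^{-q-m}\delta_0.
\end{equation}
In particular, every pair $(0,s)$ is admissible. Since $\supp\mu\cap\Cyl_s(0)\subset B_{2s}$, estimate \eqref{Lip} gives $e(0,s)\le CE(2s)$ for small $s$. Thus $e(0,s)=O(s^N)$ for every $N$.

\emph{Step 1: Exponential decay at the origin.} Set
$$I(r,\tau)=r^{\tau-m}\int_{\Cyl_{2r}(0)}|\bar y|^{-q-\tau}\,d\mu.$$
Suppose that $I(r,\tau)\le\delta_0$ for some $r\le1/4$ and $\tau\ge\tau_0$. Proposition \ref{Newton} then applies with $z_0=0$ and all sufficiently small $s$. Letting $s\to0$, we find
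$$e(0,r/16)\le2^{-K\tau},\qquad I(r/4,K\tau)\le4^{m-K\tau}2^{K\tau}\le\delta_0.$$
By \eqref{Start}, $I(1/4,\tau_0)\le\delta_0$. Induction gives
\begin{equation}\label{Exponential}
e(0,4^{-i-2})\le2^{-K^i}\qquad\text{for }i\ge1.
\end{equation}

\emph{Step 2: The barriers.} Let $R>0$ be small. For $0<\sigma\le R$ and $0<\varrho\le4R$, define
$$\omega=\sqrt{(\varrho-R)^2+\sigma^2},\qquad\Psi_\sigma(\varrho)=\big(\varrho\,(\omega+\varrho-R)\big)^{-\beta},\qquad s_\sigma(\varrho)=\frac{\varrho\,\omega}{\beta(\varrho+\omega)}.$$
Then
\begin{equation}\label{Barrier}
(\log\Psi_\sigma)'=-\frac1{s_\sigma},\qquad|s_\sigma'|\le\frac1\beta,\qquad s_\sigma\le\frac\varrho\beta,\qquad\Psi_\sigma\ge\frac1{s_\sigma}\ge\frac1R.
\end{equation}
For the last estimate, note that $\varrho(\omega+\varrho-R)\le2\varrho\omega\le16\beta Rs_\sigma\le s_\sigma$. It shows that any fixed power of $s_\sigma^{-1}$ is $e^{o(\Psi_\sigma)}$ as $R\to0$, uniformly in $\sigma$ and $\varrho$.

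We write $s_\sigma(z)=s_\sigma(|z|)$ and $\Psi_\sigma(z)=\Psi_\sigma(|z|)$. Consider the statement
\begin{equation}\tag{$H_\sigma$}
\begin{gathered}
\text{for all real $z$ with $0<|z|\le4R$, the pair $(z,s_\sigma(z))$ is admissible,}\\
\text{and }\ e(z,s_\sigma(z))\le\exp(-\Psi_\sigma(z)).
\end{gathered}
\end{equation}

Both assertions hold at every $z$ for which $\omega\ge R$. Indeed, with $\varrho=|z|$ we then have $\Psi_\sigma\le\varrho^{-2\beta}$ and $s_\sigma\ge\varrho/(5\beta)$. Hence $|\bar y|\le5\beta(s_\sigma+|\bar y-z|)$, and \eqref{Start} gives admissibility. Next, apply \eqref{Restrict} and \eqref{Exponential} with $4^{-i-2}\in[4\varrho,16\varrho)$. For $R$ small,
$$e(z,s_\sigma)\le C\varrho^{-q-m}\,2^{-(256\varrho)^{-4\beta}}\le\exp(-\varrho^{-2\beta}).$$
This proves $(H_R)$. It also proves $(H_\sigma)$, for every $\sigma$, in the range $2R\le|z|\le4R$.

\emph{Step 3: Moving the barrier.} Assume $(H_\sigma)$, and let $\sigma'=(1-\frac1{10\beta})\sigma$. We show $(H_{\sigma'})$. Using $\omega+\varrho-R=\sigma^2/(\omega+R-\varrho)$ when $\varrho<R$, one checks that
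$$\Psi_{\sigma'}\le2\Psi_\sigma,\qquad\tfrac12s_\sigma\le s_{\sigma'}\le s_\sigma.$$
By Step 2, we only need to consider $z_1$ with $0<|z_1|\le2R$. Put $s_1=s_\sigma(z_1)$, $s_1'=s_{\sigma'}(z_1)$ and $\Psi_1=\Psi_\sigma(z_1)$.

We first check admissibility. By \eqref{Barrier}, Fubini's theorem and $(H_\sigma)$,
$$\int_{0<|\bar y|\le4R}s_\sigma(\bar y)^{-q-m}\,d\mu\le C\int_{|z|\le4R}s_\sigma(z)^{-q-m-n}e^{-\Psi_\sigma(z)}\,dz\le CR^n.$$
For $0<|\bar y|\le4R$ we have $s_\sigma(\bar y)\le2(s_1'+|\bar y-z_1|)$. For $|\bar y|>4R$ we have $|\bar y|\le2|\bar y-z_1|$. Also $\mu(\{\bar y=0\})=0$. Together with \eqref{Start}, this shows that $(z_1,s_1')$ is admissible if $R$ is small.

To estimate $e(z_1,s_1')$, we apply Proposition \ref{Newton} at a center closer to the origin. Let
$$z_0=z_1-16s_1\frac{z_1}{|z_1|},\qquad s=s_\sigma(z_0),\qquad r=1024s_1,\qquad\tau=\lceil5\Psi_1/K\rceil.$$
For $R$ small, $\tau\ge\tau_0$ and $5\Psi_1\le J=K\tau\le6\Psi_1$. The ball $\{|z-z_1|\le4000s_1\}$ lies in $\{0<|z|\le4R\}$. By \eqref{Barrier}, in this ball $|s_\sigma/s_1-1|\le0.004$ and $\Psi_\sigma\ge e^{-5000}\Psi_1$. Moreover,
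$$\Psi_\sigma(z_0)\ge e^{15}\Psi_1,\qquad1000\le r/s\le1100.$$
The cylinder $\Cyl_{2r}(z_0)$ is covered by a bounded number of cylinders $\Cyl_{s_\sigma(z)}(z)$ with centers in this ball. Hence $(H_\sigma)$ and the choice of $K$ give
$$M_\tau\le Cs_1^{-q-m}\,1100^{6\Psi_1/K}\exp(-e^{-5000}\Psi_1)\le\delta_0$$
and
$$e(z_0,s)\le\exp(-e^{15}\Psi_1)\le r^{q+m}\,1100^{-18\Psi_1}\le r^{q+m}(s/r)^{3J},$$
provided $R$ is small. Proposition \ref{Newton} yields $e(z_0,r/16)\le2^{-J}\le e^{-3\Psi_1}$. Since $|z_1-z_0|+s_1'\le17s_1\le r/32$, estimate \eqref{Restrict} gives
$$e(z_1,s_1')\le Cs_1^{-q-m}e^{-3\Psi_1}\le e^{-2\Psi_1}\le\exp(-\Psi_{\sigma'}(z_1)).$$
This is $(H_{\sigma'})$. None of the smallness conditions on $R$ depends on $\sigma$.

\emph{Step 4: Conclusion.} By induction, $(H_\sigma)$ holds along a sequence $\sigma\to0$. For $0<|z|<R$, the radius $s_\sigma(z)$ has a positive limit, while $\Psi_\sigma(z)\to\infty$. Therefore $\mu(\Cyl_R(0))=0$, and $u$ is harmonic near the origin. For $s\le R$ we now have $h_{0,s}=u$. The holomorphic vector $a_u$ vanishes to infinite order at $0$, so it vanishes identically. Thus $E(r)=0$ for small $r$.
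\end{proof}

We can now prove the results from the Introduction.

\begin{proof}[Proof of Theorem \ref{Dichotomy}]
Take $x_0=0$, and suppose that b) fails. By Proposition \ref{FiniteOrder} and Lemma \ref{UCP}, $u$ is harmonic near $0$ and its defect vanishes identically. By \eqref{Taylor}, $u(z,t,0)$ is comparable to $|t-g(z)|^m$. So near $0$ the contact set is the graph of the analytic function $g$. By \eqref{Jet}, $u$ vanishes to order exactly $m$ at each point of this graph. This is a).

For the dimension bound we use a standard blow-up argument, as in \cite{FiS}. Let $S$ be the set of nondegenerate points of $\Lambda_m^n(u)$ where a) fails. Suppose that $\mathcal H^\gamma(S)>0$ for some $\gamma>n-1$. By the density theorem \cite[2.10.19]{Fed}, there are $x_0\in S$ and $r_i\to0$ with
$$\mathcal H^\gamma_\infty(S\cap B_{r_i}(x_0))\ge cr_i^\gamma.$$
Along a subsequence, the closures of $B_1\cap(S-x_0)/r_i$ converge in the Hausdorff distance to a compact set. By upper semicontinuity of $\mathcal H^\gamma_\infty$ under this convergence, the limit has positive $\mathcal H^\gamma_\infty$ measure. By b), it lies in the zero set of a nontrivial polynomial in $n$ variables, which has dimension at most $n-1$. This is a contradiction.

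Finally, let $n=1$ and $x_0\in S$. Suppose that $x_i\in\Lambda_m(u)\setminus\{x_0\}$ converge to $x_0$. Applying b) with $r_i=|x_i-x_0|$, we find a nonzero root of a nontrivial homogeneous polynomial in one variable, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\Sigma_a(u)$ be the set of singular points that have a neighborhood in which $u$ is harmonic and $\Lambda(u)$ is a $(d-2)$-dimensional analytic manifold contained in $\Sigma(u)$. Then (1) and (2) hold by definition.

If $x_0\in\Lambda_m^{d-2}(u)$, the trace of $p_{x_0}$ on $\HP$ is a positive multiple of $t^m$, so $x_0$ is nondegenerate. By Theorem \ref{Dichotomy}, the set $\Lambda_m^{d-2}(u)\setminus\Sigma_a(u)$ has dimension at most $d-3$. The lower strata have dimension at most $d-3$ by \cite{GP}. Taking the union over even $m$ gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Punch}]
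Since $U>0$, the contact set is a compact subset of $\{\varphi>0\}$. Near a contact point, the Cauchy--Kovalevskaya theorem gives an even harmonic extension of $\varphi$. Subtracting it from the even Poisson extension of $U$, we obtain a local solution to \eqref{TOP}.

By \cite[Theorem 1.1]{BFR}, every free boundary point has frequency $3/2$ or $2$. The points of frequency $3/2$ form a relatively open subset of the free boundary, which is an analytic manifold by \cite{KPS}. By Theorem \ref{Main}, the same is true of the points of frequency $2$, after removing a set of dimension at most $d-3$. The removed set is the complement of a relatively open subset of the free boundary, so it is closed.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
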